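\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\newcommand{\Sp}{\mathbb S}
\newcommand{\hr}{\hat r}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dv}{\operatorname{div}}
\newenvironment{pf}{\noindent{\bf Proof} }{\hfill$\blacksquare$\medskip}

\title{A sharp integral pinching sphere theorem in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\sc abstract}. Let $(M,g)$ be a closed manifold of sufficiently large dimension $n$, with Yamabe invariant $Y>0$. We show that if the curvature operator is at $L^{n/2}$-distance less than $Y/\sqrt{n(n-1)(n-2)}$ from a constant multiple of the identity, then the universal cover of $M$ is diffeomorphic to $\Sp^n$. The constant is optimal, and the only further manifolds in the equality case are quotients of the round cylinder. This extends the four-dimensional sphere theorem of Chang, Gursky and Yang to all large dimensions.

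\bigskip
\centerline{\bf AMS subject classification: 53C20, 53C21, 53C24, 53E20}

\section{Introduction}

A sphere theorem says that a manifold whose curvature is close to that of the round sphere is covered by the sphere. Two questions then arise: how weak the notion of closeness may be, and what the best constant is. For pointwise conditions the main tool is the Ricci flow, beginning with Hamilton's theorem on $3$-manifolds with positive Ricci curvature \cite{Ha}. Pinching of the norm of the curvature tensor was treated in all dimensions by Huisken \cite{Hu}, and with optimal constants by Margerin \cite{Ma94,Ma98}.

Our subject is the scale invariant integral form of the problem. All manifolds are connected. We write $R$, $E$ and $W$ for the scalar, trace-free Ricci and Weyl curvatures of $(M^n,g)$. We regard $Rm$ as an operator on $\Lambda^2$, equal to the identity $I$ on the unit sphere, with norm $|Rm|^2=\frac14R_{ijkl}R^{ijkl}$. The Yamabe invariant is
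$$Y=Y(M,[g])=\inf_{v\ne0}\ \|v\|_{\frac{2n}{n-2}}^{-2}\int_M\Big(\frac{4(n-1)}{n-2}|\nabla v|^2+Rv^2\Big)dV_g .$$
The model result, proved in \cite{CGY}, is four-dimensional.

\begin{thm}[Chang--Gursky--Yang]\label{CGY}
A closed Riemannian $4$-manifold with $Y>0$ and
$\int_M(|W|^2+\frac12|E|^2)\,dV_g<\frac1{24}\int_MR^2\,dV_g$
is diffeomorphic to $\Sp^4$ or $\mathbb{RP}^4$.
\end{thm}

In dimension three, Catino and Djadli \cite{CD} showed that $R>0$ and $\int|Ric|^2\le\frac38\int R^2$ force $M$ to be a spherical space form; see also Ge, Lin and Wang \cite{GLW}. Sharp three-dimensional theorems were later found by Bour and Carron \cite{BC3} and by Wang and Wei \cite{WW}. Wang and Wei also show that their $L^2$ inequality fails for $n\ge5$.

For $n\ge5$ much less is known. Hebey and Vaugon \cite{HV} proved a sphere theorem for Yamabe metrics under an $L^p$ pinching with $p>n/2$. Chen, Wei and Ye \cite{CWY} reached $p=n/2$, with a small dimensional constant. Bour and Carron \cite{BC} obtained optimal constants for the vanishing of Betti numbers; for instance, $\|E\|_{n/2}<Y/\sqrt{n(n-1)}$ implies $b_1(M)=0$. To our knowledge, no sphere theorem with the optimal $L^{n/2}$ constant was known in any dimension $n\ge5$, except for special classes of metrics such as conformally flat ones.

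\medskip
We prove such a theorem in every large dimension. Set
$$c_n=\frac1{\sqrt{n(n-1)(n-2)}}.$$

\begin{thm}\label{main}
There is an integer $n_0$ with the following property. Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge n_0$ with $Y>0$. Suppose that, for some real number $k$,
\begin{equation}\label{pinch}
\|Rm-kI\|_{n/2}\le c_n\,Y(M,[g]).
\end{equation}
Then one of the following holds.
\begin{itemize}
\item[(a)] The universal cover of $M$ is diffeomorphic to $\Sp^n$, and $M$ is diffeomorphic to a spherical space form (if $\pi_1(M)=\mathbb Z_2$, up to connected sum with a homotopy sphere).
\item[(b)] Equality holds in \eqref{pinch}, and $(M,g)$ is isometric to a quotient of a round cylinder $\mathbb R\times\Sp^{n-1}$.
\end{itemize}
\end{thm}

\begin{rem}
The product of a short circle with $\Sp^{n-1}$ is a Yamabe metric \cite{Sc} and gives equality in \eqref{pinch}, so $c_n$ is optimal. The proviso in (a) disappears if one uses Huang's preprint \cite[Corollary 1.3]{Hua}. We keep it so that our proofs do not depend on that preprint.
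\end{rem}

For a Yamabe metric and $k=R/n(n-1)$, condition \eqref{pinch} reads
$$\int_M\Big(|W|^2+\frac{|E|^2}{n-2}\Big)^{n/4}dV_g\le c_n^{n/2}\int_MR^{n/2}\,dV_g .$$
When $n=4$, the strict form of this inequality is exactly the conformally invariant hypothesis of Theorem \ref{CGY}. For metrics of constant scalar curvature we can in fact allow a Weyl tensor which is larger by a factor of order $\sqrt n$.

\begin{thm}\label{csc}
There are absolute constants $\eta>0$ and $n_0$ such that conclusion (a) holds for every closed manifold of dimension $n\ge n_0$ with constant positive scalar curvature and
$$\|E\|_{n/2}<\frac{Y}{\sqrt{n(n-1)}},\qquad \|W\|_{n/2}\le\eta\,\frac Yn .$$
\end{thm}

The first constant is optimal, as before. The second has the optimal order in $n$: the Einstein product $\Sp^2\times\Sp^{n-2}$ is a Yamabe metric by Obata's theorem, and it satisfies $\|W\|_{n/2}\le\sqrt2\,Y/n$.

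\medskip
Both theorems come from a statement about the Ricci flow, which turns integral pinching into pointwise positivity.

\begin{thm}\label{gen}
Let $(M^n,g)$ be closed with $Y>0$, and let $g(t)$ be the Ricci flow starting at $g$.
\begin{itemize}
\item[(i)] There are absolute constants $\varepsilon_0>0$ and $n_0$ such that, if $n\ge n_0$ and $\|Rm-kI\|_{n/2}\le(1+\varepsilon_0)c_nY$ for some $k\in\mathbb R$, then $g(t)$ has positive isotropic curvature for some $t$.
\item[(ii)] For each $\theta<\sqrt2$ there are $\eta(\theta)>0$ and $n_0(\theta)$ such that the same conclusion holds if $n\ge n_0$, $R$ is constant, and
\begin{equation}\label{two}
\|E\|_{n/2}\le\theta\,Y/n,\qquad\|W\|_{n/2}\le\eta\,Y/n .
\end{equation}
\item[(iii)] For each $\theta<1$ there are $\eta(\theta)>0$ and $n_0(\theta)$ such that, if $n\ge n_0$, $R>0$ and \eqref{two} holds, then the normalized Ricci flow converges to a metric of constant positive curvature.
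\end{itemize}
\end{thm}

Part (iii) makes no assumption on the oscillation of $R$, and $\Sp^1\times\Sp^{n-1}$ shows that it fails for $\theta>1$. Two questions are left open. First, our $n_0$ is effective but large, and we have not computed it; we prove no sphere theorem for $5\le n<n_0$. Second, if $k$ in \eqref{pinch} is replaced by a non-constant positive function $R/n(n-1)$, then (iii) gives the sphere theorem only with the constant $(1-o(1))c_n$.

The proofs in \cite{CGY} and \cite{CD} produce a conformal metric of positive Ricci curvature. That method cannot work in higher dimensions.

\begin{pro}\label{noconf}
For every $n\ge5$ there are metrics on $\Sp^n$ with $\|Rm-I\|_{n/2}/Y$ positive and arbitrarily small which are not conformal to any metric with $Ric\ge0$.
\end{pro}

We now describe the proof of Theorem \ref{gen}. Put $r=R/n$ and $\Box=\partial_t-\Delta$. For large $n$ and small $W$, the Ricci flow is modelled on the system $\Box r=2r^2$, $\Box E=2rE$, $\Box W=0$. The function $U=1+2tr$ is an integrating factor for this system. Dividing by $U$ creates a drift term, which the Bianchi identity makes harmless when $n$ is large. We can then compare the curvature with a solution of the heat equation, and Perelman's entropy bounds that solution in terms of $Y$ with an asymptotically optimal constant. A loss of $1+o(1)$ remains, so we do not try to exclude neckpinches. Instead we show that the flow either becomes round, or lives long enough to acquire positive isotropic curvature, a condition which the cylinder satisfies strictly. Brendle's classification \cite{Br} then applies. The exact value of $c_n$ is needed only to show that $\pi_1(M)$ is finite.

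\section{Evolution equations}

In Sections 2--7 we assume $n\ge100$. The letter $C$ denotes absolute constants, which in particular do not depend on $n$. We let $g(t)$, $0\le t<T$, be the maximal Ricci flow starting at $g$. The number $Y>0$ always refers to the initial metric. On tensors, $\Box$ is computed in evolving orthonormal frames (Uhlenbeck's trick).

For symmetric endomorphisms $A$, $B$ let $(A\wedge B)(v\wedge w)=\frac12(Av\wedge Bw+Bv\wedge Aw)$. Then $Rm=\frac r{n-1}I+\frac2{n-2}E\wedge g+W$, and
\begin{equation}\label{norm}
(n-2)|Rm-kI|^2=|E|^2+(n-2)|W|^2+\frac{n(n-2)}{2(n-1)}\big(r-(n-1)k\big)^2 .
\end{equation}
Hamilton's equation is $\Box Rm=2Q(Rm)$, where
$$2Q(Rm)_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}.$$
Let $W(E)_{ik}=W_{ijkl}E_{jl}$, and let the subscripts $0$ and $W$ denote trace-free and Weyl parts. By \cite[Section 2]{BW} (see also \cite{Hu}), $Q(W)$ is a Weyl tensor and
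\begin{equation}\label{Q}
\begin{split}
Q(Rm)={}&Q(W)+\frac2{n-2}W(E)\wedge g+\frac1{n-2}E\wedge E+\frac{2r}{n-1}E\wedge g\\
&-\frac2{(n-2)^2}(E^2)_0\wedge g+\Big(\frac{r^2}{n-1}+\frac{|E|^2}{n(n-2)}\Big)I .
\end{split}
\end{equation}
The three components of Hamilton's equation are therefore
\begin{align}
\Box r&=2r^2+\frac2n|E|^2,\label{er}\\
\Box E&=\frac{2(n-2)}{n-1}\,rE-\frac4{n-2}(E^2)_0+2W(E),\label{eE}\\
\Box W&=2Q(W)+\frac2{n-2}(E\wedge E)_W.\label{eW}
\end{align}
Put $q=|E\wedge E|$, so that $2q^2=|E|^4-\tr E^4$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{alg}
|Q(W)|\le5|W|^2,\quad |W(E)|\le2|W||E|,\quad \langle W(E),E\rangle=2\langle W,E\wedge E\rangle\le2|W|q .
\end{equation}

For an orthonormal frame $F=(e_1,\dots,e_4)$ and an algebraic curvature operator $S$, let
$$K_F(S)=\tfrac14(S_{1313}+S_{1414}+S_{2323}+S_{2424}-2S_{1234})=\langle S(z_1\wedge z_2),\bar z_1\wedge\bar z_2\rangle,$$
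where $z_1=(e_1+ie_2)/\sqrt2$ and $z_2=(e_3+ie_4)/\sqrt2$. Positive isotropic curvature means that $K_F(Rm)>0$ for all $F$. We have $K_F(I)=1$, and $|K_F(S)|$ is at most the operator norm $|S|_{op}$. By the first Bianchi identity,
$|S|^2\ge S_{1313}^2+S_{1414}^2+S_{2323}^2+S_{2424}^2+3S_{1234}^2$. Hence
\begin{equation}\label{root3}
|K_F(S)|\le|S|/\sqrt3 .
\end{equation}
We shall use the tensor maximum principle in the following form. If $K_F(\Box S)\ge a(t)$ at all points and for all frames, then $\min K_F(S)-\int^ta$ is nondecreasing in $t$. The same holds for the lowest eigenvalue of $S$ if $\Box S\ge a(t)I$.

\begin{lem}\label{Qlow}
Let $\mathcal E=n^{-2}(r^2+|E|^2)+|W|^2$. Then
$$\Box Rm\ge\Big(\frac{r^2-|E|^2}n-C\mathcal E\Big)I,\qquad K_F(\Box Rm)\ge\frac{r^2-\frac12|E|^2}n-C\mathcal E .$$
\end{lem}

\begin{pf}
Since $Ric\wedge Ric=E\wedge E+2rE\wedge g+r^2I$, formulas \eqref{Q} and \eqref{alg} give
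$|Q(Rm)-\frac1nRic\wedge Ric|_{op}\le C\mathcal E$. For real numbers $a_1,a_2$,
$$2(r+a_1)(r+a_2)=(r+a_1+a_2)^2+r^2-a_1^2-a_2^2\ge r^2-a_1^2-a_2^2 .$$
Each eigenvalue of $Ric\wedge Ric$ has the form $(r+a_1)(r+a_2)$ with $a_1^2+a_2^2\le|E|^2$. This proves the first inequality.

Next, $K_F(Ric\wedge Ric)=\det(Ric(z_i,\bar z_j))=(r+a_1)(r+a_2)$, where $a_1,a_2$ are the eigenvalues of the Hermitian matrix $E(z_i,\bar z_j)$. The vectors $z_1,z_2,\bar z_1,\bar z_2$ are orthonormal for the Hermitian product, and the block $E(\bar z_i,z_j)$ has the same norm as $E(z_i,\bar z_j)$. Hence $a_1^2+a_2^2\le\frac12|E|^2$.
\end{pf}

\section{An estimate for the heat equation}

The next lemma applies Davies' method to Perelman's entropy \cite{Pe}, as in Zhang \cite{Zh}. What matters for us is that the first factor on the right tends to $1$ as $n\to\infty$.

\begin{lem}\label{heat}
Assume that $\|R_-\|_{n/2}\le Y/4$ at $t=0$. Let $\varphi>0$ be smooth, let $h$ solve $\Box h=0$ with $h(0)=\varphi^3$, and put $\psi=h^{1/3}$. Then, for $0<t<T$,
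$$2t\psi\le\frac{n^2}{(n-2)(n-12)}\cdot\frac{n\|\varphi\|_{n/2}}{Y}.$$
\end{lem}

\begin{pf}
Write $D=\int|\nabla v|^2$ and $\cF(v)=4D+\int Rv^2$. At $t=0$, H\"older's inequality gives
$\int Rv^2\ge-\frac14\big(\frac{4(n-1)}{n-2}D+\int Rv^2\big)$. Hence $-2\Delta+R\ge0$.

This property persists under the flow (compare \cite{Cao}). Indeed, write the first eigenfunction at $t=0$ as $e^{-f/2}$, and let $f$ evolve by $\Box f=0$. The function $P=R+\Delta f-\frac12|\nabla f|^2$ is initially nonnegative, and
$$\Box P=2|Ric|^2+2\langle Ric,\nabla^2f\rangle+|\nabla^2f|^2\ge0 .$$
So $(-2\Delta+R)e^{-f/2}=Pe^{-f/2}\ge0$ at all times. It follows that, at all times,
\begin{equation}\label{FD}
\cF(v)\ge2D\ge-\int Rv^2 .
\end{equation}

At $t=0$ we deduce $Y'\|v\|^2_{2n/(n-2)}\le\cF(v)$, where $Y'=\frac{n-2}nY$. If $\int v^2=1$, Jensen's inequality then gives $\int v^2\log v^2\le\frac n2\log(\cF(v)/Y')$. Therefore
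\begin{equation}\label{LS}
\int v^2\log v^2\le\tau\cF(v)+\frac n2\log\frac n{2e\tau Y'}\qquad\text{for all }\tau>0 .
\end{equation}
This is a lower bound, independent of $\tau$, for Perelman's entropy $\mu(g,\tau)$. Since $\mu(g(t),\tau)\ge\mu(g,\tau+t)$ by \cite[Section 3]{Pe}, inequality \eqref{LS} holds for every $g(t)$.

Fix $t_*\in(0,T)$. Define $p=p(t)$ by $\frac1p=\frac6n(1-\frac t{t_*})$, and set $v=h^{p/2}/\|h^{p/2}\|_2$ and $a=1-\frac{12}n$. Then $\frac{p-2}p\ge a$. Using \eqref{FD}, and then \eqref{LS} with $\tau=a(t_*-t)$, we get
\begin{align*}
\frac d{dt}\log\|h\|_p&=\frac{p'}{p^2}\int v^2\log v^2-\frac{p-1}{p^2}\cF(v)-\frac1{p^2}\int Rv^2\\
&\le\frac6{nt_*}\Big(\int v^2\log v^2-a(t_*-t)\cF(v)\Big)\le\frac3{t_*}\log\frac n{2ea(t_*-t)Y'} .
\end{align*}
Integration over $(0,t_*)$ yields $\|h(t_*)\|_\infty\le\big(\frac n{2at_*Y'}\big)^3\|\varphi\|_{n/2}^3$, which is the claim.
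\end{pf}

\section{Gradient estimate and upper bound}

For $t>0$ we set
$$U=1+2tr,\qquad \hr=\frac U{2t}=r+\frac1{2t}.$$
Where $U>0$, let $\cL=\Box-2\nabla_{\nabla\log U}$. For any tensor $S$ we have, using \eqref{er},
\begin{equation}\label{eU}
\Box(US)=U\cL S+(\Box U)S,\qquad \frac{\Box U}U=2r+\frac{2|E|^2}{n\hr},\qquad \cL\Big(\frac rU\Big)=\frac2n\frac{|E|^2}{U^2}.
\end{equation}
As in \cite{Ha}, we control $\nabla R$ through the contracted Bianchi identity.

\begin{lem}[Gradient estimate]\label{grad}
At a point where $U>0$ and $|E|\le2\hr$,
$$|\nabla\log U|\le\frac{4\sqrt n}{n-6}\;t\,\Big|\nabla\frac EU\Big| .$$
\end{lem}

\begin{pf}
Since $\dv E=\frac{n-2}2\nabla r$, we have
$\dv\frac EU=\frac{n-2}{4t}\nabla\log U-\frac EU(\nabla\log U)$.
Now use $|E/U|\le1/t$ and $|\dv S|\le\sqrt n\,|\nabla S|$.
\end{pf}

Let $V$ be the solution of the linear equation $\Box V=0$ with $V(0)=W(0)$. It is a Weyl tensor at all times. Given weights $\alpha,\beta\ge0$, we measure the three components of the curvature by
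$$x=\frac{|E|}{\hr},\qquad\omega=2t\alpha|V|,\qquad s=\beta\Big(1-t-\frac1U\Big).$$
The following estimate is the core of the paper. Its barriers are built from a solution of the heat equation, an idea familiar from semilinear parabolic equations \cite{We}.

\begin{pro}[Upper bound]\label{UB}
Let $\frac12\le\theta<\theta'\le\frac32$ and $0<\delta<1$. There are $\mu,\eta_0>0$ and $n_1$, depending only on $\theta,\theta',\delta$, with the following property. Let $n\ge n_1$, $0<\eta\le\eta_0$, $\alpha\ge0$, $0\le\beta\le\mu n$ and $0<t_1\le\infty$. Assume that, at $t=0$,
\begin{equation}\label{H1}
\Big\|\big(|E|^2+\alpha^2|W|^2+\beta^2(r-\tfrac12)^2\big)^{1/2}\Big\|_{n/2}\le\theta\frac Yn,\qquad\big\||W|+r_-\big\|_{n/2}\le\eta\frac Yn .
\end{equation}
Assume also that, at every point with $0<t\le t_1$,
\begin{equation}\label{H2}
U\ge\mu n\ \text{ and }\ x^2+s^2\le\theta'^2\quad\Longrightarrow\quad x\le1-\delta .
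\end{equation}
Then, for all $t\in(0,T)$ with $t\le t_1$, we have $U\ge\frac12$ and
\begin{equation}\label{C1}
x^2+\omega^2+s^2\le\theta'^2,
\end{equation}
\begin{equation}\label{C2}
|V|+|W|\le C\Big(\frac\eta t+\frac{\hr}n\Big),\qquad|Rm-V|_{op}\le C\Big(\frac{\eta^2}t+\frac{\hr}n\Big).
\end{equation}
\end{pro}

\begin{pf}
{\it Step 1: the comparison function.} Take $\eta_0\le1/160$, and fix $\kappa\in(0,1)$ with $(1+\kappa)\theta^2<\theta'^2$. By \eqref{H1} and $\theta\ge\frac12$, there is a smooth function $\varphi$ such that $\int\varphi^{n/2}\le3(\theta Y/n)^{n/2}$ and, at $t=0$,
$$\varphi>\big(|E|^2+\alpha^2|W|^2+\beta^2(r-\tfrac12)^2\big)^{1/2},\qquad2\eta\varphi>|W|+r_- .$$
Let $\psi$ be as in Lemma \ref{heat}. For $n$ large, that lemma gives
\begin{equation}\label{psi}
4t^2(1+\kappa)\psi^2\le\theta'^2,\qquad\text{and in particular }t\psi\le1 .
\end{equation}
Since $\Box\psi^3=0$, concavity gives $\Box\psi\ge0$ and $\Box\psi^2\ge0$. By the maximum principle, $|V|\le2\eta\psi$ and $r\ge-2\eta\psi$. Thus $U\ge1-4\eta\ge\frac12$, which implies $|r|\le\hr$ and $1/t\le4\hr$.

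Put
$$w=\big(|W-V|-320\eta^2t\psi^2\big)_+ .$$
Then $|W|\le w+4\eta\psi$. Where $w>0$, Kato's inequality, \eqref{eW} and \eqref{alg} give
\begin{equation}\label{ew}
\Box w\le10(w+4\eta\psi)^2+\frac{2q}{n-2}-320\eta^2\psi^2\le20w^2+\frac{2q}{n-2}.
\end{equation}

{\it Step 2: the main comparison.} Define
\begin{equation}\label{X}
X=(X_1,X_2,X_3,X_4)=\Big(\frac EU,\ \frac{\sqrt{2n}\,w}U,\ \alpha V,\ \beta\Big(\frac rU-\frac12\Big)\Big).
\end{equation}
Then $2t|X_1|=x$, $2t|X_3|=\omega$ and $2tX_4=s$. We claim that
\begin{equation}\label{claim}
|X|^2<\psi^2+\kappa t\psi^3\qquad\text{for }t\le t_1 .
\end{equation}
By \eqref{psi}, this implies \eqref{C1}.

The claim holds at $t=0$. Suppose that it fails, and consider a point where equality holds for the first time. If $w$ vanishes at that point, we replace $w$ by the zero function. This lowers $|X|^2$ without changing its value at the point, and \eqref{ew} remains true. So we may assume that $X$ is smooth nearby. At this point
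\begin{equation}\label{touch}
\Box|X|^2\ge\kappa\psi^3,\qquad|X|\le2\psi,\qquad 2t|X|\le\theta'<2 .
\end{equation}
Put $\Phi^2=|E|^2+2nw^2$, so that $\Phi\le U|X|\le2\hr$. From \eqref{eU}, $\Box X_3=0$ and $\beta\le\mu n$ we obtain
$$\Box|X|^2\le\frac{2\cR}{U^2}+4\mu|X|^3+4|X||\nabla\log U||\nabla X|-2|\nabla X|^2,$$
where $\cR=\langle E,\Box E\rangle+2nw\Box w-\Phi^2\,\Box U/U$. By Lemma \ref{grad} and $16\sqrt n\le2(n-6)$, the sum of the last two terms is nonpositive. By \eqref{eE}, \eqref{alg}, \eqref{eU} and \eqref{ew}, we have $\cR\le\cR_0+16\eta\psi q$, where
$$\cR_0=-\frac{2r|E|^2}{n-1}-\frac{4\tr E^3}{n-2}-\frac{2|E|^4}{n\hr}+\Big[\frac{8(n-1)}{n-2}\,wq-4n(r-10w)w^2\Big].$$
Consequently
\begin{equation}\label{red}
\Box|X|^2\le\frac{2\cR_0}{U^2}+C(\mu+\eta)\psi^3 .
\end{equation}
We estimate $\cR_0$ in three ranges, using $w\le\Phi/\sqrt{2n}\le\sqrt{2/n}\;\hr$.

If $U\le2$, then $\cR_0\le Cn^{-1/2}\Phi^3+2r_-\Phi^2$. Hence $\cR_0/U^2\le C(n^{-1/2}+\eta)\psi^3$.

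If $2\le U\le\mu n$, then $r=(1-1/U)\hr\ge\hr/2$, and $r-10w\ge\hr/4$ for $n$ large. By Young's inequality the bracket is at most $Cq^2/(n\hr)\le C|E|^3/n$. Hence $\cR_0\le C\Phi^3/n$, and $\cR_0/U^2\le C\mu\psi^3$.

If $U\ge\mu n$, then \eqref{H2} and \eqref{touch} give $|E|\le(1-\delta)\hr$. Both $r$ and $r-10w$ equal $(1+o(1))\hr$, where $o(1)$ stands for quantities bounded by $C(n^{-1/2}+(\mu n)^{-1})$. The bracket is therefore at most
$$(1+o(1))\frac{4q^2}{n\hr}=(1+o(1))\frac{2(|E|^4-\tr E^4)}{n\hr}.$$
The terms in $|E|^4$ cancel to leading order. If $\lambda_i$ are the eigenvalues of $E$, we are left with
$$\cR_0\le-\frac2{n\hr}\sum_i\lambda_i^2(\hr+\lambda_i)^2+o(1)\frac{\hr|E|^2}n\le\big(o(1)-2\delta^2\big)\frac{\hr|E|^2}n\le0$$
for $n$ large.

In all three cases, \eqref{red} gives $\Box|X|^2\le C(\mu+\eta+n^{-1/2})\psi^3$. Choose $\mu$ and $\eta_0$ small compared with $\kappa$, and then $n_1$ large. This contradicts \eqref{touch}, and proves \eqref{claim}.

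{\it Step 3: the Weyl tensor.} By \eqref{claim} and \eqref{psi}, $|E|^2\le2\psi^2U^2\le4\psi^2+16r^2$. The function $B=\frac{20}n(r+\psi+t\psi^2)$ is positive, and $\Box B\ge\frac1n(40r^2+20\psi^2)$. Initially $w=0<B$. At a first point where $w=B$, inequality \eqref{ew} would give
$$\Box w\le20B^2+\frac2n|E|^2\le\frac C{n^2}(r^2+\psi^2)+\frac1n(32r^2+8\psi^2)<\Box B$$
for $n$ large, which is impossible. Thus $w<B\le C\hr/n$, and so $|W-V|\le C(\eta^2/t+\hr/n)$. Finally, $|V|\le2\eta/t$ and $|Rm-W|_{op}\le C(|r|+|E|)/n\le C\hr/n$. This proves \eqref{C2}.
\end{pf}

\section{Lower bound at an early singular time}

We next show that a singularity which occurs no later than $t_1$ is round. We use two known results.

\begin{thm}[B\"ohm--Wilking \cite{BW}]\label{tBW}
On a closed manifold, the normalized Ricci flow starting at a metric with positive curvature operator converges to a metric of constant positive curvature.
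\end{thm}

\begin{thm}[Ni--Wu \cite{NW}]\label{tNW}
A complete manifold of dimension $n\ge3$ with bounded curvature, $R>0$, and $Rm\ge cR\,I$ for some constant $c>0$ is compact.
\end{thm}

\begin{pro}[Lower bound]\label{LB}
In the situation of Proposition \ref{UB}, with $n_1$ enlarged if necessary, suppose that $T$ is finite and $T\le t_1$. Then $g(t)$ has positive curvature operator for some $t<T$.
\end{pro}

\begin{pf}
We work on $[T/2,T)$, and let $A$ denote constants which may depend on the flow. We have $\hr\le r+A$. Where $U\le\mu n$, both $|r|$ and $|E|$ are at most $A$. Elsewhere $|E|\le(1-\delta)\hr$, by \eqref{C1} and \eqref{H2}. Hence $r^2-|E|^2\ge\delta r^2-A$ everywhere. For $n$ large, Lemma \ref{Qlow}, \eqref{C2} and \eqref{er} give
$$\Box Rm\ge\Big(\frac\delta{2n}r^2-A\Big)I,\qquad\Box r\le3r^2+A .$$
Applying the maximum principle to $Rm-\frac\delta{6n}rI$, we obtain $Rm\ge(\frac\delta{6n}r-A)I$.

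Choose times $\tau_i\to T$ and points $p_i$ with $|Rm|(p_i,\tau_i)=\max_{M\times[0,\tau_i]}|Rm|\to\infty$, and rescale so that this maximum is $1$. By Perelman's noncollapsing theorem \cite[Section 4]{Pe} and Hamilton's compactness theorem \cite{Ha95}, a subsequence converges to a complete non-flat ancient flow with bounded curvature and $Rm\ge\frac\delta{6n}rI$. Taking the trace gives $r\ge0$, and so $Rm\ge0$. The strong maximum principle then gives $r>0$ at the final time. By Theorem \ref{tNW} the limit is compact. The convergence therefore takes place on all of $M$, and $g(\tau_i)$ has positive curvature operator for $i$ large.
\end{pf}

\section{Proof of Theorem \ref{gen}}

Each part follows from Proposition \ref{UB} with a suitable choice of $\alpha$, $\beta$ and $t_1$. We begin with the simplest. In (ii) and (iii) we may assume $\theta\ge\frac12$.

\medskip\noindent{\bf Part (iii).} Take $\alpha=\beta=0$, $t_1=\infty$, $\theta'=1-\delta=(1+\theta)/2$ and $\eta=\eta_0$. Then \eqref{H1} is our hypothesis, and \eqref{H2} is trivial. Since $R>0$, the time $T$ is finite. We conclude by Proposition \ref{LB} and Theorem \ref{tBW}.

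\medskip\noindent{\bf Part (ii).} Scale $g$ so that $r=\frac12$. Fix $\theta'\in(\theta,\sqrt2)$ and $\delta=\frac12$, and take
$$\alpha=0,\qquad\beta=\mu n,\qquad t_1=1-\frac3{\mu n}.$$
Then \eqref{H1} holds. If $t\le t_1$ and $U\ge\mu n$, then $s\ge2>\theta'$, so \eqref{H2} holds vacuously. By \eqref{C1},
$$\frac1U=1-t-\frac s\beta\ge\frac{1-t}2\qquad\text{for }t\le t_1 .$$
By \eqref{C2} the curvature stays bounded, and hence $T>t_1$.

From \eqref{er} we get $r\ge\frac1{2(1-t)}$. On $[\frac12,t_1]$ we also have $|E|\le\theta'(r+1)$. Let $c,C'>0$ denote constants depending only on $\theta'$. Since $\theta'<\sqrt2$, Lemma \ref{Qlow} and \eqref{C2} give, on this interval and for $n$ large,
$$K_F(\Box Rm)\ge\frac{4c}nr^2-C'\Big(\eta^2+\frac1n\Big)\ge\frac c{n(1-t)^2}-C'\Big(\eta^2+\frac1n\Big).$$
At $t=\frac12$ we have $\hr\le4$, so $|Rm|_{op}\le C(\eta+1/n)$. By the maximum principle, at time $t_1$,
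$$K_F(Rm)\ge\frac{c\mu}3-C'\Big(\eta+\frac1n\Big).$$
This is positive when $\eta$ is small and $n$ is large.

\medskip\noindent{\bf Part (i).} Let $\varepsilon\le10^{-4}$ be a positive absolute constant, to be fixed at the end. The constants $C$ below do not depend on $\varepsilon$, and $n$ is taken large in terms of $\varepsilon$. Put $\varepsilon_0=\varepsilon/5$ and
$$\theta^2=1+\frac\varepsilon2,\qquad\theta'^2=1+\varepsilon,\qquad\delta=\frac1{2000},$$
$$\alpha=\sqrt{n-2},\qquad\beta=\sqrt{\frac{n-2}2},\qquad\eta=\frac2{\sqrt n},\qquad t_1=1-\frac1{20\beta}.$$
Testing the Yamabe quotient with $v=1$ and using \eqref{norm}, we find
$$Y\le n(n-1)k\Vol(M)^{2/n}+n\|r-(n-1)k\|_{n/2}\le n(n-1)k\Vol(M)^{2/n}+\frac{\theta}{\beta}Y .$$
So $k>0$, and we may scale $g$ so that $(n-1)k=\frac12$. Then \eqref{norm} gives the first inequality in \eqref{H1}. The second follows from the first, because
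$$|W|+r_-\le|W|+|r-\tfrac12|\le\sqrt{\tfrac3{n-2}}\,\big(\alpha^2|W|^2+\beta^2(r-\tfrac12)^2\big)^{1/2}.$$
If $t\le t_1$ and $U\ge\mu n$, then $s\ge\frac1{20}-\frac\beta{\mu n}\ge\frac1{25}$. In that case $x^2+s^2\le\theta'^2$ implies $x^2\le1-10^{-3}$, which proves \eqref{H2}. So Proposition \ref{UB} applies.

If $T\le t_1$, we are done by Proposition \ref{LB}. Assume that $T>t_1$. We shall show that $g(t_1)$ has positive isotropic curvature.

We work on $[1-\varepsilon,t_1]$, with the notation \eqref{X}. There $1/U=1-t-s/\beta\le2\varepsilon$, so both $2r/U$ and $2\hr/U$ lie within $C\varepsilon$ of $1$. By \eqref{C1} and \eqref{C2},
$$4\big(|X_1|^2+|X_3|^2+X_4^2\big)\le1+C\varepsilon,\qquad|W|\le C\Big(\frac1{\sqrt n}+\frac Un\Big).$$
Consider the function
$$f=1+4|X_3|^2+4X_4^2+\varepsilon|X_1|^2,\qquad1\le f\le3 .$$
Since $1\le4\varepsilon^2U^2$, the error $\mathcal E$ in Lemma \ref{Qlow} is at most $C\varepsilon U^2/n$. As $\Box V=0$, that lemma gives
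\begin{equation}\label{low}
K_F\big(\Box(Rm-V)\big)\ge\frac{U^2}{8n}\big(2-4|X_1|^2-C\varepsilon\big)\ge\frac{U^2}{8n}(f-C\varepsilon).
\end{equation}

We now bound $\Box(Uf)$ from above. By \eqref{eE} and \eqref{eU},
$$|\cL X_1|\le C\Big(\frac{\hr}n+|W|\Big)|X_1|\le\frac{CU}{\sqrt n},\qquad|\cL X_4|\le\frac C{\sqrt n}.$$
By $\Box X_3=0$ and Lemma \ref{grad},
$$\cL|X_3|^2\le4|X_3||\nabla\log U||\nabla X_3|-2|\nabla X_3|^2\le2|X_3|^2|\nabla\log U|^2\le\frac Cn|\nabla X_1|^2 .$$
Adding these estimates, we get
$$\cL f\le\frac{CU}{\sqrt n}+\Big(\frac Cn-2\varepsilon\Big)|\nabla X_1|^2\le\varepsilon U .$$
Since $\Box U\le(1+C\varepsilon)U^2$, it follows from \eqref{eU} that $\Box(Uf)\le(f+C\varepsilon)U^2$. Comparing with \eqref{low}, we find an absolute constant $C_1$ such that the tensor
$$S=Rm-V-(1-C_1\varepsilon)\frac{Uf}{8n}\,I$$
satisfies $K_F(\Box S)\ge0$.

At time $1-\varepsilon$ we have $1/U=\varepsilon-s/\beta\ge\varepsilon/2$. So \eqref{C2} gives $|S|_{op}\le C/(\varepsilon n)$ at that time. By the maximum principle, $K_F(S)\ge-C/(\varepsilon n)$ at time $t_1$. At time $t_1$ we also have, using \eqref{root3},
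$$\frac1U\le\frac1\beta\Big(\frac1{20}+|s|\Big),\qquad f\ge1+\omega^2+s^2,\qquad|K_F(V)|\le\frac\omega{2\sqrt3\,t_1\alpha}.$$
Therefore
$$\frac{8n}UK_F(Rm)\ge1+\omega^2+s^2-\frac{4n}{\sqrt3\,t_1\alpha\beta}\,\omega\Big(\frac1{20}+|s|\Big)-C\varepsilon-\frac C{\varepsilon\sqrt n}.$$
The coefficient $4n/(\sqrt3\,t_1\alpha\beta)$ tends to $4\sqrt{2/3}<3.3$. Moreover $2\omega|s|\le\omega^2+s^2\le1+\varepsilon$. For $n$ large, the right-hand side is thus at least
$$1-0.65(\omega^2+s^2)-0.165\,\omega-C\varepsilon\ge0.185-C\varepsilon .$$
We fix $\varepsilon$ so that this is positive. The proof of Theorem \ref{gen} is complete.

\section{Proof of Theorems \ref{main} and \ref{csc}}

It remains to identify the topology. We use the following classification.

\begin{thm}[Brendle \cite{Br}]\label{tBr}
Let $M$ be a closed manifold of dimension $n\ge12$ with positive isotropic curvature, which contains no nontrivial incompressible $(n-1)$-dimensional space form. Then $M$ is diffeomorphic to a finite connected sum of quotients of $\Sp^n$ and $\Sp^{n-1}\times\mathbb R$ by standard isometries.
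\end{thm}

\begin{lem}\label{top}
A closed manifold of dimension $n\ge12$ with positive isotropic curvature and finite fundamental group satisfies conclusion (a) of Theorem \ref{main}.
\end{lem}

\begin{pf}
If a connected sum as in Theorem \ref{tBr} has finite fundamental group, it has no cylindrical summand and at most one summand other than $\Sp^n$. Hence the universal cover of $M$ is diffeomorphic to $\Sp^n$. For the same reason $M$ is a spherical space form, unless it contains an incompressible $N=\Sp^{n-1}/\Gamma$ with $\Gamma\ne1$.

In that case, a component of the preimage of $N$ is a sphere with stabilizer $\Gamma$. It divides $\Sp^n$ into two compact acyclic pieces. By the Lefschetz fixed point theorem, no nontrivial deck transformation preserves a piece. So $\Gamma=\mathbb Z_2$, $N$ is a one-sided $\mathbb{RP}^{n-1}$, and $M=\mathbb{RP}^n\#\Sigma$ for some $\Sigma$. Since $\pi_1(M)$ is finite, $\Sigma$ is simply connected. Then $\Sp^n$ is a connected sum of two copies of $\Sigma$, so $\Sigma$ is a homotopy sphere.
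\end{pf}

The next lemma combines the spectral observation of Bour and Carron \cite{BC,BC3} with the spectral Bonnet--Myers theorem of Antonelli and Xu \cite{AX}. We include a short proof, based on the weighted comparison argument of Wylie and Yeroshkin \cite{WY}.

\begin{lem}\label{pi1}
Suppose that $Y>0$ and $\|E\|_{n/2}\le Y/\sqrt{n(n-1)}$. Then either $\pi_1(M)$ is finite, or equality holds and $Ric\ge0$.
\end{lem}

\begin{pf}
We have $Ric\ge\rho g$, where $\rho=r-\sqrt{(n-1)/n}\,|E|$. By H\"older's inequality,
$$n\int(|\nabla v|^2+\rho v^2)\ge\Big(n-\frac{4(n-1)}{n-2}\Big)\int|\nabla v|^2+\Big(Y-\sqrt{n(n-1)}\,\|E\|_{n/2}\Big)\|v\|^2_{\frac{2n}{n-2}} .$$
So $-\Delta+\rho\ge0$. If its first eigenvalue is zero, then equality holds in the hypothesis and the eigenfunction is constant. In that case $\rho=0$, and so $Ric\ge0$.

Otherwise, approximating $\rho$ from below by a smooth function, we find a smooth $\phi$ with $\rho-\Delta\phi-|\nabla\phi|^2>0$. For $\tilde g=e^{2\phi}g$ and $f=(n-2)\phi$,
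$$Ric_{\tilde g}+\nabla^2_{\tilde g}f+\frac{df\otimes df}{n-1}=Ric_g-(\Delta_g\phi)g-\frac{n-2}{n-1}\,d\phi\otimes d\phi>0 .$$
Consider a unit speed minimizing $\tilde g$-geodesic in the universal cover. Let $H$ be the Laplacian of the distance from its initial point, and put $m=e^{2f/(n-1)}(H-f')$. The Riccati inequality for $H$ gives
$$m'\le-e^{\frac{2f}{n-1}}\Big(\frac{(H-f')^2}{n-1}+Ric_{\tilde g}+f''+\frac{f'^2}{n-1}\Big)\le-c\,(m^2+1),$$
where $Ric_{\tilde g}$ is evaluated on the tangent vector, and $c>0$ is independent of the geodesic. The length of the geodesic is therefore at most $\pi/c$, and the universal cover is compact.
\end{pf}

Under the hypotheses of Theorem \ref{csc}, the group $\pi_1(M)$ is finite by Lemma \ref{pi1}. By Theorem \ref{gen}(ii) with $\theta=6/5$, the manifold $M$ carries a metric of positive isotropic curvature. Lemma \ref{top} now proves Theorem \ref{csc}.

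Under the hypotheses of Theorem \ref{main}, $M$ carries a metric of positive isotropic curvature by Theorem \ref{gen}(i). If $\pi_1(M)$ is finite, Lemma \ref{top} gives (a).

Suppose that $\pi_1(M)$ is infinite. By \eqref{norm}, Lemma \ref{pi1} applies, and gives $Ric\ge0$ and $\|E\|_{n/2}=Y/\sqrt{n(n-1)}$. By \eqref{norm} again, equality holds in \eqref{pinch}, $W=0$, and $R$ is constant. This constant is positive because $Y>0$. By the Cheeger--Gromoll splitting theorem, the universal cover is a Riemannian product $\mathbb R\times N$. Since $W=0$, the factor $N$ has constant sectional curvature, and so it is a round sphere. This is (b), and Theorem \ref{main} is proved.

\section{Proof of Proposition \ref{noconf}}

Fix $n\ge5$. Let $h$ be the unit round metric on $\Sp^{n-1}$, and let $B\not\equiv0$ be a smooth field of trace-free symmetric endomorphisms. For small $\varepsilon>0$, let $a(y)$ be the sum of $N=\lceil\varepsilon^{-9/4}\rceil$ disjoint translates of a fixed bump function on $\mathbb R$. The metrics $h_y=h(e^{\varepsilon a(y)B}\,\cdot,\cdot)$ all have the same volume form. Put $\bar g=dy^2+h_y$.

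The metric $g_\varepsilon=(\cosh y)^{-2}\bar g$ extends smoothly to $\Sp^n$, and it is round outside the support of $a$. The first two derivatives of $\log\cosh y$ are bounded. Hence each bump contributes $O(\varepsilon^{n/2})$ to $\int|Rm-I|^{n/2}dV_{g_\varepsilon}$, uniformly in its position. Since $n/2>9/4$, we get $\|Rm-I\|_{n/2}\to0$ as $\varepsilon\to0$. Moreover $g_\varepsilon$ tends uniformly to the round metric, and $\|R-n(n-1)\|_{n/2}\to0$. So $Y(\Sp^n,[g_\varepsilon])$ tends to the Yamabe invariant of the round sphere.

Suppose that $e^{-2u}\bar g$ extends to a smooth metric on $\Sp^n$ with $Ric\ge0$. Then $\partial_yu\to\pm1$ uniformly as $y\to\pm\infty$. The slices are minimal for $\bar g$, so $Ric_{\bar g}(\partial_y,\partial_y)=-\frac14\varepsilon^2a'(y)^2|B|^2$. The conformal change formula for $Ric(\partial_y,\partial_y)$ gives
$$0\le-\tfrac14\varepsilon^2a'(y)^2|B|^2+(n-1)\partial_y^2u+\Delta_{h_y}u .$$
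Integrating over $\mathbb R\times\Sp^{n-1}$, we obtain $cN\varepsilon^2\le2(n-1)\Vol(\Sp^{n-1})$, with $c>0$ independent of $\varepsilon$. This is false for small $\varepsilon$, because $N\varepsilon^2\to\infty$.

\end{document}
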